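# Sharp non-uniqueness of Leray–Hopf solutions to the Navier–Stokes equations without vertical viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniqueness theory for the three-dimensional Navier–Stokes equations with only horizontal viscosity requires half a vertical derivative. We prove that this requirement is necessary. We give an explicit, arbitrarily small shear flow on $\mathbb T^3$, belonging to $C^s\cap H^s$ for every $s<1/2$, from which a continuum of global solutions of the unforced equations emanates. These solutions keep that regularity, are smooth for $t>0$, and satisfy the energy equality. We also prove uniqueness in $L^\infty_tC^{1/2}_x$. Thus Leray–Hopf solutions are unique in $L^\infty_tC^s_x$ if and only if $s\ge 1/2$.

## 1. Introduction

We study

$$
\partial_tu-\Delta_hu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad \Delta_h=\partial_1^2+\partial_2^2, \tag{ANS}
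$$

on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. An *energy-class solution* is a distributional solution with $u\in C_w([0,T];L^2)$ and $\nabla_hu\in L^2(0,T;L^2)$. It is a *Leray–Hopf solution* if also

$$
\|u(t)\|_2^2+2\int_0^t\|\nabla_hu\|_2^2\le\|u(0)\|_2^2. \tag{1.1}
$$

The space $H^{a,s}$ has $a$ horizontal and $s$ vertical derivatives in $L^2$.

### Previous results

On $\mathbb R^3$, Chemin, Desjardins, Gallagher and Grenier [5] proved existence in $H^{0,s}$ for $s>1/2$, locally in time and globally for small data. Iftimie [14] proved uniqueness in that range. Paicu [17] proved existence in the critical Besov space $\mathcal B^{0,1/2}$ and uniqueness in $L^\infty_tH^{0,1/2}\cap L^2_tH^{1,1/2}$; see [18] for the periodic problem. Chemin and Zhang [6] allowed negative horizontal regularity. Burq, Liu and Zhang [3] proved continuous dependence in $\mathcal B^{0,1/2}$. All these results need at least half a vertical derivative.

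Fujii and Li [9] worked in the critical spaces $\dot{\mathfrak B}^{2/p-1,1/p}_p$, which have only $1/p$ vertical derivatives. For $1\le p<3$ they constructed global solutions when the horizontal data are small and analytic in $x_3$. They obtained uniqueness for $p\le2$.

In the negative direction, Feng, Wang and Wu [8] proved norm inflation in $H^s(\mathbb R^3)$ for $0<s\le1/2$. That result concerns sequences of smooth solutions and does not address uniqueness. To my knowledge, no example of non-uniqueness for (ANS) in the energy class was known.

For the fully viscous equations, convex integration gives non-uniqueness outside the energy class [2]. Non-unique Leray–Hopf solutions have been constructed with a force [1], and recently without one [12, 13]; see also [4]. In the unforced fully viscous problem, instantaneous non-uniqueness of Leray–Hopf solutions requires unbounded data, by weak–strong uniqueness.

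### New results

For $\varepsilon>0$ put

$$
U(t,x)=2\varepsilon\sum_{j\ge1}2^{3j-j^2}e^{-4^jt}\cos\big(2^jx_2+4^{j^2}x_3\big),\qquad \bar u=(U,0,0). \tag{1.2}
$$

Then $\bar u$ solves (ANS) with zero pressure. For each $s<1/2$, this field and each of its horizontal derivatives are $O(\varepsilon)$ in $C^s\cap H^s$, uniformly in time.

**Theorem 1 (non-uniqueness).** *For all $\varepsilon,\delta>0$ there is a continuum of distinct global solutions $u$ of (ANS) with $u(0)=\bar u(0)$ and the following properties.*

1. *$u$ is smooth for $t>0$, and $\nabla_h^lu\in C([0,\infty);C^s\cap H^s)$ for all $l\ge0$ and $0\le s<1/2$.*
2. *Equality holds in (1.1) for all $t\ge0$.*
3. *The difference $u-\bar u$ belongs to $C^\infty([0,\infty)\times\mathbb T^3)$, vanishes to infinite order at $t=0$, and satisfies $\sup_{t\geq 0}\|u-\bar u\|_{H^3}\le\delta$.*

**Theorem 2 (uniqueness at the endpoint).** *Two energy-class solutions with the same initial datum coincide if both belong to $L^\infty_{t,x_1,x_2}(C^{1/2}_{x_3})$.*

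These theorems have the following consequences on $\mathbb T^3$.

- Leray–Hopf solutions are unique in $L^\infty_tC^s_x$ exactly when $s\ge1/2$.
- The vertical index $1/2$ in the Iftimie–Paicu theory cannot be lowered, even for small, bounded, horizontally smooth solutions. All the Hölder spaces above are subcritical, so this obstruction does not come from scaling.
- The Prodi–Serrin uniqueness theorem fails for (ANS), even in $L^\infty_{t,x}$.
- Without analyticity, small-data uniqueness fails in the periodic version of $\mathfrak B_p^{2/p-1,1/p}$ for every $p>2$. Indeed, its norm $\sum_{k,j\ge0}2^{(2/p-1)k+j/p}\|\Delta^h_k\Delta^v_jf\|_{L^p}$ is bounded by $C\|f\|_{C^s}$ when $1/p<s<1/2$.

The solutions extend periodically to bounded solutions on $\mathbb R^3$. I do not construct finite-energy examples on $\mathbb R^3$.

### The mechanism

The following description is motivation only. Consider one shear wave $2a\cos(kx_2+\lambda x_3)$ with $\lambda\gg k$. A slowly varying vertical displacement $\zeta$ changes its horizontal wave number to $k-\lambda\partial_2\zeta$. Horizontal viscosity then erodes the wave unevenly. The resulting Reynolds stress drives a vertical velocity through the pressure, and this can reinforce $\zeta$.

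The growth rate of this viscous instability is of order $(a^2\lambda k)^{1/3}$, and the wave lives for a time $k^{-2}$. In (1.2) we have $a^2\lambda=\varepsilon^2k^6$, so each wave amplifies a fixed low mode by about $\exp(ck^{1/3})$. The total amplification as $t\downarrow0$ is infinite, which lets a perturbation grow out of zero.

Several general ideas come from earlier work. Deriving non-uniqueness from instability follows [15, 1]. Lacunary data acting on successive viscous time scales appear in [7]. We isolate a resonant second-order term as in paracontrolled calculus [11], and invert it by Levinson's forward and backward integration [16] with a convexified weight of Carleman type. Correcting a very accurate approximate solution by a crude energy estimate follows Grenier [10]. Theorem 2 uses the $H^{0,-1/2}$ energy of [14] and an Osgood argument as in [17].

## 2. Setting

Fix $\varepsilon>0$. Constants may depend on $\varepsilon$. Write

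$$
k_j=2^j,\quad\lambda_j=4^{j^2},\quad\kappa_j=(0,k_j,\lambda_j),\quad a_j(t)=\varepsilon k_j^3\lambda_j^{-1/2}e^{-k_j^2t},
$$

so that $U=\sum_{j,\pm}a_j(t)e^{\pm i\kappa_j\cdot x}$. For $0<t\le1/2$ and $b,c>0$ we have $\sum_jk_j^be^{-ck_j^2t}\asymp t^{-b/2}$. Also

$$
\sum_jk_ja_j(0)<\infty,\qquad\sum_j\lambda_j^{1/2}a_j(t)\lesssim t^{-3/2},\qquad\sum_j\lambda_j^le^{-k_j^2t}\le e^{C_l\log^2t}. \tag{2.1}
$$

For the last bound, split the sum at $k_j=1/t$.

Define

$$
\sigma(t)=\Big(4\sum_j\lambda_jk_ja_j(t)^2\Big)^{1/3},\qquad N(t)=\int_t^1\sigma .
$$

Both functions are decreasing, and for $t\le1/2$

$$
\sigma\asymp t^{-7/6},\qquad|(\sigma^3)'|\lesssim t^{-9/2},\qquad N\asymp t^{-1/6}. \tag{2.2}
$$

We work on $(0,T]$, where $T\le1/2$ is small and $N(T)\ge1$.

Let $\mathbb P$ be the Leray projector. For divergence-free $w$, the field $\bar u+w$ solves (ANS) precisely when

$$
(\partial_t-\Delta_h-L)w=-\mathbb P\operatorname{div}(w\otimes w), \tag{2.3}
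$$

where

$$
Lw=-U\partial_1w-(w\cdot\nabla U)e_1+2\nabla\Delta^{-1}\partial_1(w\cdot\nabla U).
$$

We use this formula for all vector fields $w$. It gives

$$
\operatorname{div}Lw=-U\partial_1\operatorname{div}w. \tag{2.4}
$$

The operator $L$ preserves the $x_1$-frequency, and its last two components depend only on $V=(w_2,w_3)$.

For $\xi=(\alpha,m,n)\in\mathbb Z^3$ put $\xi'=(m,n)$ and $h(\xi)=\alpha^2+m^2$. Let

$$
If(t)=\int_0^te^{(t-r)\Delta_h}f(r)\,dr,\qquad Jf=I(\sigma f).
$$

Until smoothness is established, equations are understood in Duhamel form for each Fourier coefficient, with zero initial value. Let $Y_c$ be the Banach space of fields with measurable Fourier coefficients and finite norm

$$
\|w\|_{Y_c}=\sum_{\alpha\in\mathbb Z}\ \sup_{0<t\le T}\ e^{(c+|\alpha|/4)N(t)}\sum_{\xi_1=\alpha}|\hat w(t,\xi)|.
$$

**Proposition 3.** *For sufficiently small $T$ the following hold.*

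*(i) There is a real $w^0\in Y_{1/5}\setminus\{0\}$, with Fourier support in $\{|\xi_1|=1\}$, such that $(\partial_t-\Delta_h-L)w^0=0$.*

*(ii) There is a linear operator $S$ on real fields such that*

$$
(\partial_t-\Delta_h-L)Sf=f,\qquad\|Sf\|_{Y_{1/5}}\lesssim\|\langle\nabla\rangle f\|_{Y_{3/10}}.
$$

## 3. Proof of Proposition 3

Fix $\alpha\ne0$ and consider fields $V=(V_2,V_3)$ with Fourier support in $\{\xi_1=\alpha\}$. **Constants in this section are independent of $\alpha$ and of small $T$.** Put

$$
|V|_s=\sum_{\xi}|\xi|^s|\hat V(\xi)|,\qquad\nu=\frac{1+|\alpha|}4,\qquad\phi=\nu N+N^{1/2},
$$

$$
\|V\|=\sup_{0<t\le T}e^{\phi(t)}\big(|V(t)|_0+t^{1/2}|V(t)|_{1/2}\big).
$$

For $|b|\le10$ and small $T$, differentiating $t^{b+7/6}e^{-\phi}$ and using (2.2) gives

$$
\int_0^tr^be^{-\phi(r)}\,dr\lesssim\nu^{-1}t^{b+7/6}e^{-\phi(t)}. \tag{3.1}
$$

Thus each time integration gains $t^{7/6}$ and absorbs one factor of $|\alpha|$.

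### 3.1. The principal part

Write $\kappa_j\cdot V=k_jV_2+\lambda_jV_3$. The last two components of $L$ send a mode $\hat Ve^{i\xi\cdot x}$ to modes at the frequencies $\eta=\xi\pm\kappa_j$, with amplitudes

$$
-i\alpha a_j(t)\hat V\ \pm\ 2i\alpha a_j(t)\frac{\eta'}{|\eta|^2}\,\kappa_j\cdot\hat V. \tag{3.2}
$$

Let $R$ consist of the second terms in (3.2) for which $|\eta|\le\lambda_j/4$. Their input frequencies satisfy $|\xi|\ge3\lambda_j/4$. Let $P$ consist of all remaining terms. Their amplitudes are $O(|\alpha|a_j(t)|\hat V|)$. By (2.1),

$$
\begin{gathered}
|PV|_0\lesssim|\alpha||V|_0,\qquad|PV|_{1/2}\lesssim|\alpha|\big(|V|_{1/2}+t^{-3/2}|V|_0\big),\\
|RV|_1\lesssim|\alpha|\min\big(t^{-3/2}|V|_{1/2},\ |V|_1\big).
\end{gathered} \tag{3.3}
$$

Set $\mathcal P=IP$ and $\mathcal R=IR$. We must solve $(1-\mathcal P-\mathcal R)V=I(f_2,f_3)$. We shall use the identity

$$
(1+\mathcal R)(1-\mathcal P-\mathcal R)=1-\mathcal P-\mathcal R\mathcal P-\mathcal R^2. \tag{3.4}
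$$

Define an operator $\mathcal K$, diagonal in frequency, by

$$
\widehat{\mathcal KV}(\xi)=\mathbf c(\xi)\,\widehat{J^3V_3}(\xi),\qquad\mathbf c=(c_2,c_3)=-\frac{2\alpha^2m}{|\xi|^2}(m,n).
$$

Note that $|c_2|\le2\alpha^2$ and $|c_3|\le\alpha^2$.

**Lemma 4.** *We have $\mathcal P+\mathcal R\mathcal P+\mathcal R^2=\mathcal K+\mathcal E$, where $\|N\mathcal EV\|\lesssim\|V\|$.*

*Proof.* Let $\|V\|=1$, so that $|V|_0\le e^{-\phi}$ and $|V|_{1/2}\le t^{-1/2}e^{-\phi}$. Each error term must gain a factor $t^{1/6}\asymp1/N$. By (3.1) and (3.3),

$$
\begin{aligned}
|\mathcal PV|_0&\lesssim t^{7/6}e^{-\phi},&t^{1/2}|\mathcal PV|_{1/2}&\lesssim t^{1/6}e^{-\phi},\\
|\mathcal RV|_1&\lesssim t^{-5/6}e^{-\phi},&|\mathcal R^2V|_1&\lesssim t^{1/3}e^{-\phi}.
\end{aligned} \tag{3.5}
$$

So $\mathcal P$ and $\mathcal R^2$ are error terms.

The operator $\mathcal R\mathcal P$ is an absolutely convergent sum over paths

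$$
\xi\longrightarrow\xi\pm\kappa_i\longrightarrow\eta=\xi\pm\kappa_i\pm\kappa_j,\qquad|\eta|\le\lambda_j/4,
$$

with independent signs. If $\eta\ne\xi$, lacunarity gives $|\eta-\xi|\ge\lambda_j/2$. Hence $|\xi|\ge\lambda_j/4$ and $\lambda_j\le2\lambda_j^{1/2}|\xi|^{1/2}$. These paths therefore contribute to $|\mathcal R\mathcal PV(t)|_1$ at most

$$
C\alpha^2\int_0^tt_1^{-3/2}\int_0^{t_1}|V(r)|_{1/2}\,dr\,dt_1\lesssim t^{1/3}e^{-\phi}.
$$

They too are error terms.

It remains to compute the loops $\xi\to\xi\pm\kappa_j\to\xi$, where $\lambda_j\ge4|\xi|$. Put $\tau=t-r$ and

$$
\beta_j^\pm=\frac{|\kappa_j|^2-|\xi|^2}{|\xi\pm\kappa_j|^2}=1+O(|\xi|/\lambda_j).
$$

The scalar product of (3.2) with $\kappa_j$ equals $i\alpha a_j\beta_j^\pm\,\kappa_j\cdot\hat V$. So the loops contribute to $\widehat{R\mathcal PV}(t,\xi)$ exactly

$$
\frac{2\alpha^2\xi'}{|\xi|^2}\int_0^t\sum_{\lambda_j\ge4|\xi|}\sum_\pm\pm\,a_j(t)a_j(r)e^{-h(\xi\pm\kappa_j)\tau}\beta_j^\pm\,\kappa_j\cdot\hat V(r,\xi)\,dr. \tag{3.6}
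$$

We change the kernel of this integral in four steps.

(a) Replace $\beta_j^\pm\kappa_j\cdot\hat V$ by $\lambda_j\hat V_3$. The difference is $O((|\xi|+k_j)|\hat V|)$, so the kernel changes by $O(\alpha^2)$. Since $a_j(r)e^{-k_j^2\tau}=a_j(t)$, the new kernel, acting on $\hat V_3$, is

$$
-\frac{4\alpha^2\xi'}{|\xi|^2}e^{-h(\xi)\tau}\sum_{\lambda_j\ge4|\xi|}\lambda_ja_j(t)^2\sinh(2mk_j\tau).
$$

(b) Replace $\sinh$ by its argument. We have $|\sinh x-x|\le|x|^3e^{|x|}$ and $2|m|k_j\le m^2/2+2k_j^2$. Hence

$$
e^{-m^2\tau}a_j(t)^2\big|\sinh(2mk_j\tau)-2mk_j\tau\big|\lesssim|m|k_j^3\tau^2a_j(r)^2.
$$

The kernel changes by $O(\alpha^2\tau^2r^{-9/2})$.

(c) Extend the sum to all $j$. Since $\sum_{\lambda_j<4|\xi|}\lambda_jk_ja_j(t)^2\lesssim|\xi|$ and $|m|\tau e^{-m^2\tau}\le1$, the kernel changes by $O(\alpha^2)$. It now equals $\mathbf c(\xi)\sigma(t)^3\tau e^{-h(\xi)\tau}$.

(d) Replace $\sigma(t)^3\tau$ by $\sigma(t)\sigma(r)(N(r)-N(t))$. The latter lies between $\sigma(t)^3\tau$ and $\sigma(r)^3\tau$. By (2.2), the kernel changes by $O(\alpha^2\tau^2r^{-9/2})$.

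The final kernel is that of $\mathbf c\,\sigma J^2$, and applying $I$ gives $\mathcal K$. The errors are diagonal in $\xi$, with kernels $O(\alpha^2(1+\tau^2r^{-9/2}))$. After applying $I$, these two terms involve two and four time integrations respectively. By (3.1) they gain $t^{7/3}$ and $t^{14/3-9/2}=t^{1/6}$. ∎

### 3.2. A right inverse

Some modes grow faster than the weight $e^{-\phi}$ and others more slowly, with no gap between them. The term $N^{1/2}$ in $\phi$ gives a uniform estimate across this transition.

**Lemma 5.** *There is a linear operator $\mathcal G$ such that*

$$
(1-\mathcal K)\mathcal GF=F,\qquad\|\mathcal GF\|\lesssim N(T)^{-1/4}\|NF\|.
$$

*Proof.* Fix $\xi$ and write $h=h(\xi)$. Let $\theta$ be a complex cube root of $c_3(\xi)$, so that $|\theta|\le|\alpha|^{2/3}$. The function

$$
\gamma(t)=\operatorname{Re}\theta-\nu-\tfrac12N(t)^{-1/2}-h/\sigma(t)
$$

is decreasing. Let $t_*=\sup\big(\{0\}\cup\{t\in(0,T]:\gamma(t)>0\}\big)$. For a scalar function $f$ define

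$$
y(t)=\int_{t_*}^t\exp\Big(\int_r^t(\theta\sigma-h)\Big)\sigma(r)f(r)\,dr,\qquad G_\theta f=f+\theta y. \tag{3.7}
$$

After multiplication by $e^{\phi(t)-\phi(r)}$, the exponential in (3.7) has modulus $\exp\int_r^t\sigma\gamma$. Put

$$
p=N(t)^{1/2},\qquad q=N(r)^{1/2},\qquad\omega=(q-p)/\sqrt q .
$$

For $r$ between $t_*$ and $t$ we have $(t-r)\gamma(r)\le0$. Also $h/\sigma$ is increasing. For either order of $r$ and $t$, it follows that

$$
\int_r^t\sigma\gamma\le-\frac12\int_r^t\sigma\,\big(N^{-1/2}-N(r)^{-1/2}\big)=-\frac{\omega^2}2 .
$$

The remaining weight in the norm is $\mu(t)=1+(t|\xi|)^{1/2}$. By (2.2) and the inequalities $\omega^2\ge q-2p$ and $p\ge1$,

$$
\mu(t)/\mu(r)\lesssim\max(1,q/p)^6\le(2+\omega^2)^6.
$$

Therefore

$$
(\mu e^\phi|y|)(t)\lesssim\int_0^T(2+\omega^2)^6e^{-\omega^2/2}\,(N\mu e^\phi|f|)(r)\,\frac{\sigma(r)\,dr}{N(r)}. \tag{3.8}
$$

The kernel in (3.8) does not depend on $\xi$ or $\theta$, so we may sum over $\xi$ under the integral. Since $d\omega/dq\ge1/(2\sqrt q)$,

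$$
\frac{\sigma(r)\,dr}{N(r)}=\frac{2|dq|}q\le4N(T)^{-1/4}|d\omega|.
$$

For $|\alpha|<512$ and any choice of roots $\theta(\xi)$, this proves

$$
\|G_\theta f\|\lesssim N(T)^{-1/4}\|Nf\|. \tag{3.9}
$$

If $|\alpha|\ge512$, then $|\theta|\le\nu/2$, so $\gamma\le-\nu/2$ and $t_*=0$. Put $x=N(r)-N(t)\ge0$. The weighted kernel for $\theta y$ is then bounded by $C\nu e^{-\nu x/2}(1+x)^3\,dx/N(T)$. This gives (3.9) uniformly in $\alpha$.

These bounds imply $y(0+)=0$. Since $y'+hy=\sigma G_\theta f$, we obtain $y=JG_\theta f$, that is, $(1-\theta J)G_\theta=1$. Summing over the three cube roots, counted with multiplicity, gives

$$
(1-c_3J^3)\,\frac13\sum_\theta G_\theta=\frac13\sum_\theta(1+\theta J+\theta^2J^2)=1.
$$

Define, mode by mode,

$$
(\mathcal GF)_3=\frac13\sum_\theta G_\theta F_3,\qquad(\mathcal GF)_2=F_2+c_2J^3(\mathcal GF)_3.
$$

By (3.1), $\|Jf\|\lesssim\nu^{-1}\|f\|$. Since $|c_2|\le2\alpha^2$, the lemma follows. ∎

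### 3.3. Completion of the proof

By Lemmas 4 and 5 we can fix $T$ so small that $\|\mathcal G\mathcal E\|\le1/2$ for every $\alpha\ne0$. Let $f$ have $x_1$-frequency $\alpha$, and put

$$
A_\alpha=\sup_te^{(3/10+|\alpha|/4)N}|\langle\nabla\rangle f|_0,\qquad F=(1+\mathcal R)I(f_2,f_3).
$$

Since $3/10>1/4$, we have $|f|_1\lesssim A_\alpha e^{-\phi}$. By (3.1) and (3.3), $\|NF\|\lesssim A_\alpha$.

Given any $V^0$ with $\|V^0\|<\infty$ and $\mathcal KV^0=V^0$, set

$$
V=(1-\mathcal G\mathcal E)^{-1}(V^0+\mathcal GF). \tag{3.10}
$$

Then $\|V\|\lesssim\|V^0\|+A_\alpha$ and $(1-\mathcal K-\mathcal E)V=F$. By (3.4), the field

$$
Z=(1-\mathcal P-\mathcal R)V-I(f_2,f_3)
$$

satisfies $Z=-\mathcal RZ$. By (3.5), $|Z|_{1/2}=O(t^{-5/6}e^{-\phi})$, so (3.3) shows that $|Z|_1$ is bounded. It also gives $|Z(t)|_1\le C|\alpha|\int_0^t|Z|_1$. Hence $Z=0$, and $V$ solves the last two components of the linear equation. For $\alpha=0$ we simply take $V=I(f_2,f_3)$.

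The first component must satisfy

$$
w_1=I(-U\partial_1w_1+g_1),\qquad g_1=f_1-(1-2\partial_1^2\Delta^{-1})(V_2\partial_2U+V_3\partial_3U).
$$

For fixed $\alpha$, this is a Volterra equation with a kernel bounded in the norm $|\cdot|_0$. Its solution obeys

$$
|w_1(t)|_0\le\int_0^te^{(C|\alpha|-\alpha^2)(t-r)}|g_1(r)|_0\,dr\lesssim(\|V^0\|+A_\alpha)\,e^{-(1/5+|\alpha|/4)N(t)}.
$$

Here we used (2.1) and $e^{C\log^2t}\lesssim e^{N/20}$. Take $V^0=0$, sum over $\alpha$, and take real parts. This proves (ii).

For (i), take $\alpha=1$, $f=0$ and $\xi^0=(1,1,-1)$. Then $h(\xi^0)=2$ and $\mathbf c(\xi^0)=\frac23(-1,1)$. With $\theta_0=(2/3)^{1/3}$, put

$$
V^0=(-1,1)\,e^{-2t-\theta_0N(t)}e^{i\xi^0\cdot x}.
$$

We have $\theta_0JV^0=V^0$, and hence $\mathcal KV^0=V^0$. Also $\|V^0\|<\infty$, because $\theta_0>1/2=\nu$. The field (3.10) is nonzero, since $(1-\mathcal G\mathcal E)^{-1}$ is injective. The corresponding $w$ has $x_1$-frequency $1$, so its real part $w^0$ is also nonzero. ∎

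## 4. Proof of Theorem 1

The time $T$ is now fixed. Let $z>0$ be a small parameter. Constants below do not depend on $z$.

### Step 1. A truncated equation

Let $\Lambda(t)=e^{N(t)/20}$, and let $\Pi_t$ be the projection onto frequencies $|\xi|\le\Lambda(t)$. Put $B(v,w)=\Pi_t\mathbb P\operatorname{div}(v\otimes w)$. Multiplication maps $Y_{1/5}\times Y_{1/5}$ into $Y_{2/5}$, and $\Lambda^2=e^{N/10}$. Hence

$$
\|\langle\nabla\rangle B(v,w)\|_{Y_{3/10}}\lesssim\|v\|_{Y_{1/5}}\|w\|_{Y_{1/5}}.
$$

By Proposition 3 and the contraction principle, the equation $w=zw^0-SB(w,w)$ has a real solution for small $z$. It satisfies

$$
(\partial_t-\Delta_h-L)w=-B(w,w),\qquad\|w-zw^0\|_{Y_{1/5}}\lesssim z^2. \tag{4.1}
$$

In particular,

$$
\sum_\xi(1+|\xi_1|)|\hat w(t,\xi)|\lesssim ze^{-N(t)/5}. \tag{4.2}
$$

### Step 2. Decay at high frequencies

Let $\rho(x)=\exp\big((\log(e+x))^{1/3}\big)$ for $x\ge0$. This function is increasing and concave, with $x\rho'(x)\le\rho(x)/3$ and $\rho'(x)\lesssim(1+x)^{-1/2}$. Consequently

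$$
\rho(x+y)\le\rho(x)+\tfrac12\rho(y)\qquad(0\le y\le x). \tag{4.3}
$$

We claim that, for small $z$,

$$
\sup_{0<t\le T}\sum_\xi e^{\rho(|\xi|)}|\hat w(t,\xi)|\lesssim z. \tag{4.4}
$$

For $M\ge1$ put $\ell(\xi)=\min(|\xi|,M)$. With $V=(w_2,w_3)$, define

$$
d(t,\xi)=e^{\rho(\ell(\xi))}\big(|\hat w_1|+(1+\ell(\xi))|\hat V|\big),\qquad D(t)=\sum_\xi d(t,\xi).
$$

By (4.2), $\sum_\xi(1+|\xi_1|)d(t,\xi)$ is bounded for each $M$. We estimate $Lw$ and $B(w,w)$ in the weighted norm defining $D$, uniformly in $M$.

Consider an interaction $\xi\to\eta=\xi\pm\kappa_j$ in $L$. Suppose first that $\ell(\eta)\ge2\lambda_j^2$. Then $\ell(\xi)\ge\lambda_j^2$ and

$$
|\rho(\ell(\eta))-\rho(\ell(\xi))|\le2\lambda_j\rho'(\lambda_j^2)\lesssim1.
$$

So the weights at $\xi$ and $\eta$ are comparable. The factor $\lambda_j/|\eta|$ in the pressure term is bounded. The factor $\lambda_j$ in $(w\cdot\nabla U)e_1$ is absorbed by the extra weight on $V$. This interaction therefore contributes at most $Ca_j(0)(1+|\xi_1|)d(t,\xi)$.

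By (4.2), all the interactions with $\ell(\eta)<2\lambda_j^2$ together contribute at most

$$
Cz\sum_j\lambda_j^3\exp\big(\rho(2\lambda_j^2)-k_j^2t-N(t)/5\big)\lesssim z.
$$

Indeed, $k_j^2t+N(t)/5\gtrsim2^{j/6}$, as one sees by treating $t\ge1/k_j$ and $t<1/k_j$ separately. On the other hand, $\rho(2\lambda_j^2)\le\exp(Cj^{2/3})$ and $\log\lambda_j\lesssim j^2$.

By (4.3), Cauchy–Schwarz and (4.2), the nonlinear term contributes at most

$$
C\Lambda^2D\sum_\xi e^{\rho(\ell(\xi))/2}|\hat w|\lesssim e^{N/10}D^{3/2}\big(ze^{-N/5}\big)^{1/2}\le D^{3/2}.
$$

Integrate the equations for the moduli of the Fourier coefficients and sum over $\xi$. The dissipation absorbs the factors $|\xi_1|$, since $C(1+|\xi_1|)-h(\xi)$ is bounded above. We obtain

$$
D(t)\le Cz+C\int_0^t(D+D^{3/2}).
$$

For small $z$ this gives $D\lesssim z$ on $(0,T]$. Letting $M\to\infty$ proves (4.4).

Since $\rho(x)/\log x\to\infty$, interpolating between (4.2) and (4.4) gives

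$$
\|w(t)\|_{C^l}\le C_l\,ze^{-N(t)/10}\qquad(l\ge0). \tag{4.5}
$$

By (4.1), $w$ is then locally Lipschitz in $t>0$ with values in each $H^l$. By (2.4),

$$
(\partial_t-\Delta_h+U\partial_1)\operatorname{div}w=0.
$$

Thus $\|\operatorname{div}w\|_2$ is nonincreasing. It tends to zero as $t\downarrow0$, so $\operatorname{div}w=0$.

### Step 3. Removing the truncation

The field $v=\bar u+w$ solves (ANS) with the force $g=(1-\Pi_t)\mathbb P\operatorname{div}(w\otimes w)$. By (4.3), (4.4), (4.5) and (2.1),

$$
\|g(t)\|_{H^l}\le C_lz^2e^{-\rho(\Lambda(t))/2}\le C_lz^2\exp\big(-\tfrac12e^{ct^{-1/18}}\big),\qquad\|v(t)\|_{C^{l+1}}\le e^{C_l\log^2t}.
$$

We use the classical local theory: smooth divergence-free data have a unique smooth solution, which continues as long as its $H^3$ norm stays bounded. The energy proof for the Euler equations applies unchanged, because horizontal viscosity has a favorable sign. If $u$ is such a solution and $\psi=u-v$, the standard commutator estimate gives, for integers $l\ge3$,

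$$
\frac d{dt}\|\psi\|_{H^l}\le C_l\big(\|v\|_{C^{l+1}}+\|\psi\|_{H^3}\big)\|\psi\|_{H^l}+\|g\|_{H^l}. \tag{4.6}
$$

Take $t_n\downarrow0$, and let $u^n$ solve (ANS) with $u^n(t_n)=v(t_n)$. As long as $\|u^n-v\|_{H^3}\le1$, Gronwall's inequality gives

$$
\|(u^n-v)(t)\|_{H^l}\le C_lz^2\int_0^t\exp\big(e^{C_l\log^2r}-\tfrac12e^{cr^{-1/18}}\big)\,dr\le C_l'z^2e^{-1/t}. \tag{4.7}
$$

For small $z$, the case $l=3$ closes the bootstrap on $[t_n,T]$. Then (4.7) holds there for every $l$. By Arzelà–Ascoli, a subsequence converges to a smooth solution $u$ of (ANS) on $(0,T]$ that also satisfies (4.7).

By (4.5) and (4.7), $\|(u-\bar u)(t)\|_{H^l}\le C_lze^{-ct^{-1/6}}$ for every $l$. Every space-time derivative of $U$ is bounded by $e^{C\log^2t}$. Differentiating (2.3) in time therefore shows that $u-\bar u$ is smooth up to $t=0$ and vanishes there to infinite order.

The series (1.2) and each of its horizontal derivatives converge in $C^s\cap H^s$ for $s<1/2$, uniformly for $t\ge0$. This gives property 1 on $[0,T]$. The energy equality holds between positive times by smoothness, and extends to $t=0$ by continuity in $L^2$.

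### Step 4. Global existence

We first recall why small $H^3$ data are global. We have

$$
\tfrac12\tfrac d{dt}\|u\|_{H^3}^2+\|\nabla_hu\|_{H^3}^2=-Q(u,u,u),\qquad Q(a,b,c)=\sum_{|\beta|\le3}\int[\partial^\beta,a\cdot\nabla]b\cdot\partial^\beta c,
$$

and $Q$ is a bounded trilinear form on $H^3$. Write $u=u^\flat+u^\sharp$, where $u^\flat$ is the horizontal mean. Terms with exactly one factor $u^\sharp$ vanish on horizontal integration. The term with no factor $u^\sharp$ vanishes because $\nabla_hu^\flat=0$ and $u^\flat_3$ is constant in space. By Poincaré's inequality,

$$
|Q(u,u,u)|\lesssim\|u\|_{H^3}\|\nabla_hu\|_{H^3}^2.
$$

So there is $\delta_0>0$ such that the $H^3$ norm is nonincreasing once it is below $\delta_0$.

We may assume $\delta<\delta_0$. Choose $T_1>T$ such that $\|\bar u(t)\|_{H^3}\le\delta/4$ for $t\ge T_1$. Apply (4.6) on $[T,T_1]$ with $v=\bar u$ and $g=0$. For small $z$, the solution extends to $T_1$, and $\|u-\bar u\|_{H^3}\le\delta/4$ on $[0,T_1]$. Then $\|u(T_1)\|_{H^3}\le\delta/2$. Hence $u$ is global, and properties 1–3 hold for all time.

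### Step 5. A continuum of solutions

By (4.1) and (4.7),

$$
u-\bar u=zw^0+O(z^2)\quad\text{in }L^\infty(0,T;L^2).
$$

So for small $z$ there are $t_0>0$ and $\xi$ with $\xi_1=1$ such that $\hat u(t_0,\xi)\ne0$. The translates $u(t,x+ae_1)$, $0\le a<2\pi$, are therefore pairwise distinct. Since $\bar u$ does not depend on $x_1$, they all have the initial datum $\bar u(0)$ and satisfy properties 1–3. ∎

## 5. Proof of Theorem 2

Let $u,v$ be the two solutions and put $w=u-v$. Constants may depend on their $L^\infty_{t,x_1,x_2}(C^{1/2}_{x_3})$ norms. For some pressure $\pi$,

$$
\partial_tw-\Delta_hw+\nabla\pi=-\sum_{l=1}^2\partial_l(u_lw+w_lv)-\partial_3(w_3v)-\partial_3(u_3w). \tag{5.1}
$$

Let $A$ be the multiplier $\max(1,|\xi_3|)^{-1}$, and put $E=\langle Aw,w\rangle$. Since $u$ and $v$ are bounded, $A^{1/2}w$ lies in $L^2_t(H^{1,0}\cap H^{0,1/2})$ and its time derivative lies in the dual space. Thus $E$ is absolutely continuous, $E(0)=0$, and we may test (5.1) with $Aw$.

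Let $\Delta^v_j$, $j\ge0$, be inhomogeneous vertical Littlewood–Paley blocks, supported in $2^{j-1}\le|\xi_3|\le2^{j+1}$ for $j\geq1$. Put

$$
x_j=2^{-j/2}\|\Delta_j^vw\|_2,\qquad y_j=x_j+2^{-j/2}\|\nabla_h\Delta^v_jw\|_2,\qquad Z=\sum_jx_j,\qquad Y^2=\sum_jy_j^2.
$$

Then $E\asymp\sum_jx_j^2\le Z^2$ and $Y^2\asymp E+\|\nabla_hA^{1/2}w\|_2^2$. If $b$ is a component of $u$ or $v$, then

$$
\|\Delta^v_j(b\,\Delta^v_if)\|_2\lesssim\|\Delta^v_if\|_2\times\begin{cases}1,&|i-j|\le2,\\2^{-\max(i,j)/2},&|i-j|\ge3.\end{cases} \tag{5.2}
$$

In the second case, only vertical frequencies of $b$ of size $\gtrsim2^{\max(i,j)}$ contribute.

We show that each term on the right of (5.1) contributes $O(ZY)$.

*The horizontal terms.* By (5.2),

$$
2^{-j/2}\|\Delta^v_j(bw)\|_2\lesssim\sum_{|i-j|\le2}x_i+2^{-j/2}Z.
$$

Hence $\|A^{1/2}(bw)\|_2\lesssim Z$. Horizontal integration by parts gives the bound $CZY$.

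*The term $\partial_3(w_3v)$.* Incompressibility gives $\|\Delta^v_iw_3\|_2\lesssim2^{-i/2}y_i$. By (5.2), $\sup_j2^{j/2}\|\Delta^v_j(w_3v)\|_2\lesssim Y$. Therefore $|\langle\partial_3(w_3v),Aw\rangle|\lesssim ZY$.

*The term $\partial_3(u_3w)$.* The operator $H=A\partial_3$ has symbol $i\operatorname{sgn}\xi_3$ and is skew-adjoint. Hence

$$
\langle\partial_3(u_3w),Aw\rangle=\tfrac12\langle[H,u_3]w,w\rangle.
$$

The commutator couples vertical frequencies $n,n'$ only when $\operatorname{sgn}n\ne\operatorname{sgn}n'$. In that case $|n-n'|\ge\max(1,|n|,|n'|)$. In the pairing of $\Delta_i^vw$ with $\Delta_j^vw$, we may therefore replace $u_3$ by a smooth truncation to nonzero vertical frequencies $\gtrsim2^{\max(i,j)}$.

Since $\partial_3u_3=-\operatorname{div}_hu_h$, this truncation equals $\operatorname{div}_hb_{ij}$ for a field with $\|b_{ij}\|_\infty\lesssim2^{-3\max(i,j)/2}$. Horizontal integration by parts gives

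$$
|\langle[H,u_3]\Delta^v_iw,\Delta^v_jw\rangle|\lesssim2^{-(i+j)/4}(x_iy_j+y_ix_j).
$$

The sum over $i,j$ is $O(ZY)$.

Absorbing the dissipation, we obtain $E'\lesssim Z^2$. Since $w$ is bounded in $L^2$, we have $Z\lesssim\sqrt{(n+1)E}+2^{-n/2}$ for every integer $n\ge0$. Optimizing in $n$ gives

$$
E'\lesssim E\log(e+1/E).
$$

Osgood's lemma and $E(0)=0$ give $E\equiv0$. ∎
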